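\documentclass[10pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\G}{\mathcal G}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\GSO}{{\rm GSO}}
\newcommand{\GSpin}{{\rm GSpin}}
\newcommand{\Ad}{{\rm Ad}}
\newcommand{\As}{{\rm As}}
\newenvironment{result}[1]{\par\medskip\noindent{\bf #1}\quad\itshape}{\par\medskip}

\title{Poles of $L$-functions and Tate classes\\ for all Hilbert modular fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\tableofcontents

\addcontentsline{toc}{section}{Introduction}
\section*{Introduction}

Fix a totally real field $K$ of degree $4$ and a compact open subgroup $C$ of $\GL(2,\A_{K,f})$, small enough for the Hilbert modular variety of level $C$ to be smooth. Let $X$ be a smooth projective toroidal compactification of this variety over $\Q$, and put $V_\ell=H^4_{et}(X_{\overline\Q},\Q_\ell)$. For a number field $k$, write $\G_k$ for its absolute Galois group and $\mathcal Z^2(X_k)$ for the $\Q$-space of $k$-rational cycles of codimension $2$ modulo homological equivalence. Let $S$ be a finite set of primes containing those above $\ell$ and those of bad reduction. Tate's conjectures predict that the three numbers
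$$
r_{{\rm alg},k}=\dim\mathcal Z^2(X_k),\qquad r_{\ell,k}=\dim V_\ell(2)^{\G_k},\qquad r_{{\rm an},k}=-{\rm ord}_{s=3}L^S(s,V_\ell/k)
$$
are equal. The last one makes sense only after the $L$-function has been continued to $s=3$.

Extending the work of Harder, Langlands and Rapoport on surfaces ([HLR]), Ramakrishnan obtained the continuation and the functional equation when $k$ is abelian and {\it $K$ has a quadratic subfield} ([Ra3], Theorem A). For $K/\Q$ Galois he also compared the three numbers on the non-CM part. Virdol applied potential modularity to zeta functions of this kind in order to enlarge the base field (see [Vi]). Getz and Hahn ([GH]) counted the non-CM Tate classes for Galois $K$ of any degree and large $\ell$, and proved that they are algebraic when they have rank at most one. The quadratic subfield is essential to the analytic argument of [Ra3], which builds an $L$-function of degree $16$ in two quadratic steps. This leaves out the fields with Galois group $A_4$ or $S_4$, and for these we know of no earlier proof of continuation. Our main result has no hypothesis on $K$.

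Call a function {\it elementary} if it is a finite product of exponentials $e^{as}$, non-zero rational functions of $p^{-s}$ for primes $p$, and factors $\Gamma(as+b)^{\pm1}$.

\begin{result}{Theorem A}
Let $K$ be any totally real quartic field and $X$ a Hilbert modular fourfold attached to $K$, of any level. Let $k$ be a solvable Galois extension of a totally real number field. Then
\begin{enumerate}
\item[(i)] $L^S(s,V_\ell/k)$ is meromorphic on $\C$, and $L^S(s,V_\ell/k)=\gamma(s)L^S(5-s,V_\ell/k)$ with $\gamma$ elementary;
\item[(ii)] $r_{{\rm an},k}=r_{\ell,k}$. This equality also holds on each Hecke component, whether CM or not.
\end{enumerate}
\end{result}

The fields $k$ allowed include all abelian, totally real and CM fields. The method also settles the continuation of Asai $L$-functions of type $(2,4)$ in general, removing the intermediate field from Theorem 7.1 of [Ra3].

\begin{result}{Theorem B}
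Let $K/F$ be any quartic extension of number fields and $\pi$ a unitary cuspidal representation of $\GL(2,\A_K)$. Then the partial Asai $L$-function $L^S(s,\pi;r_{K/F})$, of degree $16$, is meromorphic on $\C$, and it equals $L^S(1-s,\pi^\vee;r_{K/F})$ times an elementary function.
\end{result}

We now turn to cycles. To a non-CM cusp form $\pi$ contributing to $V_\ell$ we attach the smallest subfield $F_\pi$ of $K$ such that the projective Galois representation of $\pi$ extends to $\G_{F_\pi}$. Let $T(\pi)$ be the space of Tate classes over $\overline\Q$ in the $16$-dimensional component $V(\pi)$. By {\it modular cycles} we mean the components of the Hecke translates of the Hilbert modular and quaternionic surfaces attached to quadratic subfields of $K$. Their span contains the twisted Hirzebruch--Zagier cycles of [Ra3].

\begin{result}{Theorem C}
Let $K$ and $\ell$ be arbitrary, and let $\pi$ be non-CM. Then $T(\pi)$ has dimension $0$, $1$ or $2$ according as $F_\pi$ has degree $4$, $2$ or $1$. It is spanned by modular cycles, except when $F_\pi=\Q$ and $K$ is not biquadratic. In the exceptional case the modular cycles span a subspace of dimension $1$ or $0$, according as $K$ has a quadratic subfield or not.
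\end{result}

Outside the exceptional case, then, all three ranks agree on the $\pi$-component for $k$ as in Theorem A. In the next statement a prime on a rank denotes its non-CM part.

\begin{result}{Corollary D}
\begin{enumerate}
\item[(i)] If $K$ has Galois group $S_4$, then $r'_{{\rm alg},k}=r'_{\ell,k}=r'_{{\rm an},k}$ at every level and for every abelian number field $k$.
\item[(ii)] Let $K$ have Galois group $A_4$ or $S_4$. Suppose that above each rational prime $p$ there is a prime $\mathfrak p$ of $K$, unramified over $p$, with $\GL(2,\mathfrak O_{\mathfrak p})\subset C$. Then $r_{{\rm alg},k}=r_{\ell,k}$ for every $k$, and both equal $r_{{\rm an},k}$ for $k$ as in Theorem A.
\end{enumerate}
\end{result}

Part (ii) applies whenever $K$ has square-free discriminant and the level is prime to it and divisible by no rational prime.

We do not prove the algebraicity of the exceptional classes in Theorem C, or of CM Tate classes in general. Nor do we identify $\gamma(s)$ with the product of the conjectural local factors. Note that Theorem A(ii) of [Ra3] is stated for all Galois $K$. For $K$ cyclic and $F_\pi=\Q$, Theorem C shows that the cycles used there reach only one of the two Tate classes. We therefore regard that case as open and make no use of it.

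\medskip

Here is the plan of the proof. Brauer's theorem replaces the Galois group of $K$ by its nilpotent subgroups. The $2$-groups yield to the method of [Ra3]. The {\it first difficulty} is the group of order $3$. It leads to the $L$-function of $\As_{L/E}(\pi_1)\otimes\pi_0$, where $L/E$ is cyclic cubic and $\pi_1,\pi_0$ are forms on $\GL(2)$. The $8$-dimensional object $\As_{L/E}(\pi_1)$ is not known to be automorphic. However, two twists of it add up to the half-spin representation of the orthogonal parameter ${\rm Ind}_L^E(\Ad\,\pi_1)\oplus1$. This parameter is automorphic on $\SO(10)$, and the half-spin $L$-function of $\GSO(10)\times\GL(2)$ occurs in the Eisenstein series of $E_7$.

The {\it second difficulty} is that the orthogonal parameter and the central character determine the spin parameter only up to one sign at each prime. We determine these signs by a cubic base change for $\GSO(10)$. Over $L$ the parameter becomes endoscopic, and a theorem of Xu identifies it. Since $3$ is odd, the signs over $E$ can then be recovered.

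This step uses Arthur's classification ([A]) and the stable twisted trace formula ([MW]). The results on which those books were conditional have been supplied in the preprints [AGIKMS] and [HD].

\section{Hecke components and their Tate classes}

Identify $\overline\Q_\ell$ with $\C$. View $K$ inside $\overline\Q$, with Galois closure $\tilde K$, and put $I={\rm Hom}(K,\overline\Q)$. We write $\As$ for tensor induction along a field extension or an \'etale algebra. It is transitive in towers and compatible with extension of the base field. Let $\chi_\ell$ be the cyclotomic character.

By sections 3 and 4 of [Ra3], which assume nothing about the subfields of $K$,
$$
V_\ell(2)\otimes\overline\Q_\ell\ =\ H_0\ \oplus\ \bigoplus_\pi V(\pi)\otimes\pi_f^C. \leqno(1.1)
$$
Here $H_0$ is spanned by algebraic classes, and $\pi$ runs over the unitary cuspidal representations of parallel weight $2$. The span of the algebraic classes decomposes accordingly. By Brylinski--Labesse ([BrL]) and the semisimplicity theorem of Nekov\'a\v r ([Ne]),
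$$
V(\pi)\ \simeq\ \As_{K/\Q}(\rho)(2), \leqno(1.2)
$$
where $\rho$ is the two-dimensional representation of $\G_K$ attached to $\pi$ ([Ta1]). Depending on conventions one should read $\pi^\vee$ here; it is a twist of $\pi$, and the choice will not matter. The representation $\rho$ is irreducible and totally odd, with Hodge--Tate weights $0,1$, and $\chi_\ell\det\rho$ has finite order. The twist in (1.1) moves the Tate point to $s=1$.

Let $\pi$ be non-CM for the rest of this section. Then the image under $\rho$ of every open subgroup is Zariski dense in $\GL(2)$. Otherwise the identity component of the closure would be a torus, non-central because the weights differ, and $\rho$ would be induced from a quadratic extension.

For $\tau,\tau'\in I$, write $\tau\sim\tau'$ if the conjugates $\Ad\,\rho^\tau$ and $\Ad\,\rho^{\tau'}$ are isomorphic on an open subgroup. Here $\Ad$ is the three-dimensional adjoint representation. The relation is $\G_\Q$-stable, so its classes are the fibres of restriction to a subfield $F$ of $K$. Put $m=[K:F]$.

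Let $P\rho$ be the projectivization of $\rho$. For $g\in\G_F$, Zariski density gives a unique $r(g)\in{\rm PGL}(2,\overline\Q_\ell)$ such that $P\rho(ghg^{-1})=r(g)P\rho(h)r(g)^{-1}$ for $h$ near $1$. By uniqueness, $r$ is a homomorphism extending $P\rho$. Conversely, if $P\rho$ extends to $\G_{F'}$, then embeddings agreeing on $F'$ are equivalent. Hence $F=F_\pi$. It also follows that $\sim$ can be tested on $\G_{\tilde K}$, by Frobenius traces, so $F$ does not depend on $\ell$. By Tate's lifting theorem (see [Pa]) we may write
$$
\rho\ =\ \rho_0|_{\G_K}\otimes\eta, \leqno(1.3)
$$
with $\rho_0$ a representation of $\G_F$ and $\eta$ a character. Put $A=\Ad\,\rho_0$ and $B={\rm sym}^4\rho_0\otimes(\det\rho_0)^{-2}$.

\begin{result}{Proposition 1.4}
\begin{enumerate}
\item[(a)] If $m=1$, then $V(\pi)$ is irreducible on every open subgroup, so $T(\pi)=0$.
\item[(b)] If $m=2$, then $V(\pi)\simeq\As_{F/\Q}(A\otimes\mu)\oplus{\rm Ind}_F^\Q(A\otimes\mu')\oplus\nu$ for characters $\mu,\mu',\nu$ of finite order, and $T(\pi)=\nu$.
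\item[(c)] If $m=4$, then $V(\pi)\simeq\nu\otimes\left(B\oplus(A\otimes\alpha_3)\oplus\alpha_2\right)$ with $\nu$ of finite order, and $T(\pi)=\nu\otimes\alpha_2$. Here $\alpha_3$ and $\alpha_2$ are the standard and the two-dimensional irreducible representations of $S_4$, restricted to ${\rm Gal}(\tilde K/\Q)$.
\end{enumerate}
\end{result}

\begin{proof}
As in [GH], Goursat's lemma shows that a small open subgroup acts on $V(\pi)$ with Zariski closure the image of $\SL(2)^{4/m}$. Each factor acts diagonally on the tensor factors in one class. This gives (a), and identifies $T(\pi)$ in (b) and (c) once the decompositions are known.

If $m=2$, then (1.3) gives $\As_{K/F}(\rho)(1)\simeq(A\otimes\mu)\oplus\mu\delta$, where $\delta$ is the character of $K/F$. Now apply $\As_{F/\Q}$. If $m=4$, then $V(\pi)$ is a twist of $\rho_0^{\otimes4}$, with $\G_\Q$ also permuting the factors, and Schur--Weyl duality applies. In the two cases $\mu^2$, respectively $\nu^2$, is the transfer of $\chi_\ell\det\rho$. So all the characters have finite order.
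\end{proof}

\section{The cubic Asai representation inside a half-spin representation}

Let $G$ be the split group $\GSO(10)$. Its dual $\hat G=\GSpin(10,\C)$ has a projection $p:\hat G\to\SO(10,\C)$ with kernel $\C^\ast$, and a spinor norm $n$ with $n(z)=z^2$ on $\C^\ast$. If an automorphic representation has Satake parameters $c_v$, then $p(c_v)$ belongs to its restriction to $\SO(10)$ and $n(c_v)$ to its central character. Twisting by a Hecke character $\chi$ of the similitude factor multiplies $c_v$ by $\chi(v)\in\C^\ast$.

Write $\C^{10}$ as the orthogonal sum of a line and three copies of $\mathfrak{sl}(2)$. The even Clifford group of each copy is $\GL(2,\C)$, and these three groups commute. The cyclic permutation of the copies has a unique lift $t$ of order $3$ in ${\rm Spin}(10,\C)$. We obtain a homomorphism
$$
\xi:\ \GL(2,\C)^3\rtimes\langle t\rangle\ \longrightarrow\ \hat G,\qquad n(\xi(g_1,g_2,g_3))=\det(g_1g_2g_3).
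$$
Let $\As$ be the natural representation of the source on $(\C^2)^{\otimes3}$, and let $\kappa$ be a non-trivial character of $\langle t\rangle$.

\begin{result}{Lemma 2.1}
\begin{enumerate}
\item[(a)] Either half-spin representation $\Delta$ satisfies $\Delta\circ\xi\simeq\As\otimes(\kappa\oplus\kappa^2)$.
\item[(b)] Let $x\in\hat G$ be semisimple, with $1$ an eigenvalue of $p(x)$. Then the class of $x$ is fixed by the outer automorphism coming from ${\rm O}(10)$. If $-1$ is also an eigenvalue, then $x$ is conjugate to $-x$.
\end{enumerate}
\end{result}

\begin{proof}
(a) The weights of $\Delta$ are $\frac12(\pm1,\dots,\pm1)$ with a fixed parity of signs. The diagonal torus of $\SL(2)^3$ lies in the first three coordinates, so each weight of $(\C^2)^{\otimes3}$ occurs twice. The scalars act in the same way on both spaces. Hence $\Delta\circ\xi\simeq\As\otimes U$, for a two-dimensional representation $U$ of $\langle t\rangle$. Let $\zeta=e^{2\pi i/3}$. The eigenvalues of $p(t)$ are $\zeta$ and $\zeta^{-1}$ three times each, and $1$ four times. So $t$ has trace $2(\zeta+\zeta^{-1})^3=-2$ on $\Delta$. Its trace on $\As$ is $2$, so its trace on $U$ is $-1$.

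(b) The eigenspaces for $1$ and $-1$ are non-degenerate. An anisotropic eigenvector $a$ for $1$ commutes with $x$ in the Clifford algebra, and conjugation by $a$ represents the outer automorphism. If $b$ is an anisotropic eigenvector for $-1$, then $ab\in\hat G$ anticommutes with $x$.
\end{proof}

\section{A transfer to $\GSO(10)$}

Let $\pi$ be a unitary cusp form on $\GL(2)$ over a number field, with central character $\omega$. The representations $\Ad\,\pi$ and $\Ad^4\pi={\rm sym}^4\pi\otimes\omega^{-2}$ are automorphic and self-dual, with trivial central character ([GJ], [K]). Call $\pi$ {\it general} if $\Ad^4\pi$ is cuspidal; then $\Ad\,\pi$ is cuspidal too. A form which is not general comes from a dihedral, tetrahedral or octahedral representation of the Weil group ([KSh2]). We also need the product $\pi\boxtimes\pi'$ on $\GL(4)$. It is cuspidal if $\pi,\pi'$ are non-dihedral and not twists of each other ([Ra1]).

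Let $L/E$ be a cyclic cubic extension of number fields. Identify a generator $\sigma$ of its Galois group with $t$, so that $\kappa$ becomes a Hecke character of $E$. Let $\pi_1$ be a unitary cusp form on $\GL(2)/L$, with Satake parameters $g_w$. Let $\pi_2,\pi_3$ be its conjugates and $\omega_i$ the central character of $\pi_i$. For almost all places $v$ of $E$, define a class in $\hat G$ by
$$
e_v=\xi(g_{w_1},g_{w_2},g_{w_3})\ \hbox{ if $v$ splits},\qquad e_v=\xi((g_w,1,1)t)\ \hbox{ if $v$ is inert},
$$
where the $w$'s are the places above $v$. For any family $b=(b_v)$ of classes, let $b^L$ be the family $b^L_w=b_v^{f(w/v)}$ over $L$, with $f(w/v)$ the residue degree. Thus $e^L_w$ is the image under $\xi$ of the parameters of $\pi_1,\pi_2,\pi_3$ at $w$.

\begin{result}{Theorem 3.1}
Suppose that $\pi_1$ is general and that $\Ad\,\pi_1$ is not $\sigma$-invariant. Then $G(\A_E)$ has a unitary, globally generic, cuspidal representation $\Pi$ with Satake parameter $e_v$ for almost all $v$.
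\end{result}

The proof takes up the rest of this section. By [AC], the automorphic induction of $\Ad\,\pi_1$ to $\GL(9)/E$ is cuspidal. It is self-dual of odd degree, hence of orthogonal type, and its central character is trivial. Put
$$
\phi=I_L^E(\Ad\,\pi_1)\boxplus1,\qquad\hbox{so that}\qquad\phi_L=\Ad\,\pi_1\boxplus\Ad\,\pi_2\boxplus\Ad\,\pi_3\boxplus1 .
$$
By automorphic descent, a sum of distinct orthogonal cusp forms, of total degree $10$ and with trivial central character, is the lift of a globally generic cuspidal representation of split $\SO(10)$ ([GRS]; see also [CKPS], section 7). Apply this to $\phi$, and extend the result to a unitary cuspidal representation $\Pi$ of $G(\A_E)$ ([Xu1], Lemma 5.3). We take $\Pi$ trivial on the central subgroup $\R_{>0}$. It is generic, since Whittaker integrals only involve $\SO(10)$. Let $c$ be its Satake family. Then $p(c_v)$ and $p(e_v)$ are conjugate in $\GL(10,\C)$. Our task is to arrange $c=e$ by twisting $\Pi$.

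\begin{result}{Lemma 3.2}
The family $c^L$ belongs to a discrete automorphic representation of $G(\A_L)$.
\end{result}

\begin{proof}
We compare trace formulas, in the manner of [Lab].

{\it Step 1.} Call a family $b$ over $E$ {\it decomposable} if $p(b)$ is the family of an isobaric sum $\psi\boxplus\psi'$ with both degrees at least $2$. If $b^L=c^L$, then $b$ is not decomposable. Indeed, $\psi_L$ would be a $\sigma$-invariant partial sum of $\phi_L$ by [JS], and such sums have degree $0$, $1$, $9$ or $10$.

By [A], automorphic representations of quasi-split groups $\SO(2a)$ lift weakly to $\GL(2a)$. So the automorphic families of proper Levi subgroups of $G$ are decomposable. The proper elliptic endoscopic groups $G'$ of $G$, and their iterated endoscopic groups, are similitude groups of products of at least two even orthogonal groups ([Xu1], section 2). By the recursive definition of the stable distribution $S^{G'}_{\rm disc}$, the families occurring in it are decomposable too. Consequently, if $b^L=c^L$, then
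$$
S^G_{{\rm disc},b}(h)\ =\ I^G_{{\rm disc},b}(h)\ =\ {\rm tr}\,(h\mid L^2_{{\rm disc},b}), \leqno(3.3)
$$
where the subscript $b$ selects the part with Satake family $b$.

{\it Step 2.} Consider the twisted space $\tilde G=(R_{L/E}G)\sigma$. The $L$-group of $R_{L/E}G$ is $\hat G^3\rtimes W_E$, where $W_E$ acts by powers of the cyclic shift $\hat\sigma$. We claim that every elliptic endoscopic datum of $\tilde G$ is an elliptic datum of $G$, followed by the diagonal embedding of $\hat G\times W_E$.

Let $(G',\mathcal H,\tilde s)$ be such a datum, with $\tilde s\in\hat G^3\hat\sigma$. The group $\mathcal H$ commutes with $\tilde s$ up to a locally trivial central cocycle. This cocycle is a coboundary, because $H^1(W_E,Z(\hat G)^3)={\rm Hom}(W_L,Z(\hat G))$. So we may assume that $\mathcal H$ centralizes $\tilde s$, and that $\tilde s=(s,1,1)\hat\sigma$. Then $\hat G'$ is the connected centralizer of $s$, embedded diagonally, and $\mathcal H$ centralizes $\tilde s^3=(s,s,s)$.

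Suppose $p(s)$ had an eigenvalue $\lambda\ne\pm1$. Scaling its eigenspaces for $\lambda$ and $\lambda^{-1}$ inversely would give a torus in ${\rm Spin}(10)$ which is central in $\mathcal H$ but not in $\hat G$. This contradicts ellipticity. Hence $s=zu$ with $z\in\C^\ast$ and $u^2=1$. The element $s_1=z^{1/3}u$ is a cube root of $s$ with the same centralizer, and we may conjugate $\tilde s$ to $(s_1,s_1,s_1)\hat\sigma$. Anything commuting with this element commutes with its cube, hence with $(s_1,s_1,s_1)$, hence with $\hat\sigma$. So $\mathcal H$ lies in the diagonal $\hat G\times W_E$ and centralizes $s_1$, which proves the claim. Up to equivalence, only one datum has $G'=G$.

{\it Step 3.} Fix a large finite set $\Sigma$ of places, take unit elements as test functions outside $\Sigma$, and fix the infinitesimal character given by $\Pi$. The stabilization ([MW], Th\'eor\`eme X.8.1) expresses $I^{\tilde G}_{{\rm disc},c^L}(f)$ as a sum of positive multiples of $S^{G'}_{{\rm disc},b'}(f^{G'})$, over the elliptic data and the families $b'$ mapping to $c^L$. By Steps 1 and 2 it reduces to
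$$
I^{\tilde G}_{{\rm disc},c^L}(f)\ =\ \iota\sum_{b^L=c^L}{\rm tr}\,(f^G\mid L^2_{{\rm disc},b}),\qquad\iota>0. \leqno(3.4)
$$

We choose $f$ so that no cancellation occurs. Let $v\in\Sigma$ split in $L$, as all archimedean places do. Then $h\otimes h\otimes h$ transfers to $h*h*h$. Take $h=h_0*h_0^\ast$, with $h_0$ in the Hecke algebra and $\Pi_v(h_0)\neq0$.

Now let $v\in\Sigma$ be non-split. For $x\in G(E_v)$ the element $x\sigma$ has norm $x^3$, and cubing is a local homeomorphism at $1$. Harish-Chandra descent at $\sigma$, whose centralizer is $G$, therefore shows that every function supported close enough to $1$ is a transfer (cf.\ [Lab], chapter 3). Choose $f_v$ with transfer the characteristic function of a small compact open subgroup fixing a non-zero vector of $\Pi_v$.

Then $f^G$ is a positive semi-definite operator on every unitary representation, and it is non-zero on $\Pi$. So (3.4) is non-zero. Hence $c^L$ occurs in a representation induced from the discrete spectrum of a Levi subgroup of $G/L$. A proper Levi subgroup would give a partial sum $\psi\boxplus\psi^\vee$ of $\phi_L$. This is impossible, because the cuspidal summands of $\phi_L$ are self-dual and distinct.
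\end{proof}

\begin{result}{Lemma 3.5}
There is a unitary Hecke character $\chi$ of $L$ with $c^L_w=\chi(w)e^L_w$ for almost all $w$.
\end{result}

\begin{proof}
We use Theorems 1.1 and 1.2 of [Xu2]. The first says that the discrete representations of $\GSO(2a)$ with given central character, and given generic Arthur parameter on $\SO(2a)$, all lie in twists of one global packet by Hecke characters. The second concerns a discrete parameter $\phi'\boxplus\phi''$. It says that this packet is, up to such a twist, the endoscopic transfer of the packets of $\phi'$ and $\phi''$, provided one of these parameters has no constituent of ``GL-type''. Constituents of degree $1$ or $3$ are never of that type. Packets are taken modulo the outer automorphism at each place, which is harmless here by Lemma 2.1(b).

Take $\phi'=\Ad\,\pi_1\boxplus\Ad\,\pi_2$ and $\phi''=\Ad\,\pi_3\boxplus1$. These are the parameters of the cuspidal representations
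$$
(\pi_1\boxtimes\pi_2)\otimes\omega_1\omega_2\quad\hbox{of}\quad\GSO(6)=(\GL(4)\times\GL(1))/\{(z,z^{-2})\},
$$
$$
\pi_3\otimes\pi_3\quad\hbox{of}\quad\GSO(4)=(\GL(2)\times\GL(2))/\{(z,z^{-1})\}.
$$
Their Satake parameters are the images of those of the $\pi_i$ under the natural maps $\GSpin(3)^2\to\GSpin(6)$ and $\GSpin(3)\to\GSpin(4)$. So the transferred packet has Satake family $e^L$.

The representation of Lemma 3.2 has the same parameter $\phi_L$. Its central character therefore agrees with that of the transferred packet on the adelic centre of $\SO(10)$. The ratio of the two is then the square of a Hecke character, since an element of $L$ which is everywhere locally a square is a square. After a twist the central characters agree, and Xu's theorems give the assertion.
\end{proof}

\begin{result}{Lemma 3.6}
The character $\chi$ is $\sigma$-invariant.
\end{result}

\begin{proof}
Put $\epsilon=\chi^\sigma/\chi$, and suppose $\epsilon\neq1$. Both $c^L$ and $e^L$ are $\sigma$-invariant, so $\epsilon(w)e^L_w$ is conjugate to $e^L_w$. Applying $n$ gives $\epsilon^2=1$. Taking traces on $\Delta$ shows that whenever $\epsilon(w)=-1$, the Satake parameter of some $\pi_i$ at $w$ has trace zero. We rule this out by a Rankin--Selberg positivity argument.

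Let $u_i(w^j)$ be the trace of the $j$-th power of the parameter of $\pi_i$ at $w$ on the virtual representation $1-\Ad+\Ad^4$. It is real, and $u_i(w)=3$ if that parameter has trace zero. Put $u=(u_1,u_2,u_3)$. The quadratic form
$$
q(x)=4(x_1^2+x_2^2+x_3^2)-(x_1x_2+x_2x_3+x_3x_1)
$$
is positive definite, and its minimum on each plane $x_i=3$ is $243/7>34$. Hence, summing over the good places and letting $s\to1^+$,
$$
\sum_{w,\,j\geq1}\frac{(1-\epsilon(w)^j)\,q(u(w^j))}{j\,(Nw)^{js}}\ \geq\ 34\log\frac1{s-1}+O(1). \leqno(3.7)
$$

The left side is a combination of logarithms of Rankin--Selberg $L$-functions of the cusp forms $1$, $\Ad\,\pi_i$, $\Ad^4\pi_i$, and of their twists by $\epsilon$. None of these functions vanishes at $s=1$. The twisted ones have no pole there, because the forms have odd degree and trivial central character. Among the untwisted ones, each $u_i^2$ contributes a pole of order $3$. Each $u_iu_{i'}$ with $i\ne i'$ contributes a pole of order at least $1$. So the left side of (3.7) is at most $(36-3)\log\frac1{s-1}+O(1)$, a contradiction.
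\end{proof}

\begin{proof}[Proof of Theorem 3.1]
As $L/E$ is cyclic, Lemma 3.6 gives $\chi=\chi_0\circ N_{L/E}$ with $\chi_0$ unitary. Twisting $\Pi$ by $\chi_0^{-1}$, we get $c^L=e^L$. The families $n(c)$ and $n(e)$ belong to the central character of $\Pi$ and to $\omega_1|_{\A_E^\ast}$. These characters agree on norms from $L$, so they differ by a power of $\kappa$. Twisting $\Pi$ by $\kappa$ preserves $c^L$ and multiplies the central character by $\kappa^2$. So we may also assume $n(c)=n(e)$.

At split places we now have $c_v=e_v$. Let $v$ be inert. The classes $p(c_v)$ and $p(e_v)$ are conjugate in ${\rm O}(10)$ and have the eigenvalue $1$, so they are conjugate in $\SO(10)$. Comparing spinor norms gives $c_v=\pm e_v$.

Suppose the sign is negative. Cubing shows that $e_v^3=\xi(g_w,g_w,g_w)$ is conjugate to its negative. Its trace on $\Delta$ is $2({\rm tr}\,g_w)^3$, so ${\rm tr}\,g_w=0$ and $\Ad\,g_w$ has the eigenvalue $-1$. The characteristic polynomial of $p(e_v)$ is $(Y-1)\det(Y^3-\Ad\,g_w)$, which therefore has both $1$ and $-1$ as roots. By Lemma 2.1(b), $-e_v$ is conjugate to $e_v$. So $c_v=e_v$ in all cases.
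\end{proof}

\section{Asai $L$-functions of type $(2,4)$}

Call a partial Euler product {\it good} if it is meromorphic on $\C$ and equals the dual product at $1-s$ times an elementary function. This property survives products, quotients and changes of the set $S$, which we enlarge as needed.

Rankin--Selberg $L$-functions of pairs of unitary cusp forms are good and do not vanish at $s=1$. They have a pole there, a simple one, exactly when the forms are dual ([JPSS2], [JS], [Sh1]).

We also use the following theorem of Shahidi ([Sh1], Theorem 5.1; [Sh2], Theorem 3.5). Let $M$ be a maximal Levi subgroup of a quasi-split group, and let $r_1,r_2,\dots$ be the graded pieces of the dual nilradical. For a unitary, globally generic cusp form on $M$, each $L^S(s,r_i)$ is good, and $\prod_iL^S(1+is,r_i)$ has no zero at $s=0$.

Applied to ${\rm U}(a,a)$, this shows that the Asai $L$-function of a unitary cusp form on $\GL(a)$, relative to a quadratic extension, is good and has no zero at $s=1$. The same holds for its twists by unitary characters, since these can be absorbed into the form.

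\begin{result}{Proposition 4.1}
Let $L/E$ and $\pi_1$ be as in Theorem 3.1, and let $\pi_0$ be a unitary cusp form on $\GL(2)/E$. Then the degree $16$ function $L^S(s,\As_{L/E}(\pi_1)\otimes\pi_0)$ is good. It is holomorphic and non-zero at $s=1$ if
$$
R(s)=L^S\left(s,(\pi_{0,L}\boxtimes\pi_1)\times(\pi_2\boxtimes\pi_3)\right)
$$
is holomorphic and non-zero there.
\end{result}

\begin{proof}
For $j\in\Z/3$, put
$$
\Lambda_j(s)=L^S(s,\As_{L/E}(\pi_1)\otimes\pi_0\otimes\kappa^j),\qquad D_j(s)=L^S(s,\Pi\times(\pi_0\otimes\kappa^j);\Delta\otimes{\rm std}),
$$
with $\Pi$ given by Theorem 3.1. Then $\Lambda_0\Lambda_1\Lambda_2=R$. By Lemma 2.1(a) we have $D_j=\Lambda_{j+1}\Lambda_{j+2}$. Hence
$$
\Lambda_j\ =\ R/D_j. \leqno(4.2)
$$

Let $M$ be the Levi subgroup of type $D_5\times A_1$ in the split, simply connected group $E_7$. The dual nilradical has two graded pieces, of dimensions $32$ and $10$. As the dual group is adjoint, $\hat M$ acts faithfully on the first piece. Its image there is that of $\hat G\times\GL(2,\C)$ under $\Delta\otimes{\rm std}$. So there is a surjection $\hat G\times\GL(2,\C)\to\hat M$ with central kernel, under which
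$$
r_1=\Delta\otimes{\rm std},\qquad r_2=p\otimes n\otimes\det .
$$
The twist in $r_2$ is forced, because $r_2$ is a quotient of $\wedge^2r_1$.

The dual map $M\to G\times\GL(2)$ is an isogeny on derived groups. Pull back the forms in $\Pi\times(\pi_0\otimes\kappa^j)$ along it and take a generic irreducible summand. Shahidi's theorem then shows that $D_j$ is good. By (4.2), so is $\Lambda_j$.

Now suppose $R$ has order zero at $s=1$. Let $d_j$ be the order of pole of $\Lambda_j$ there, so that $d_0+d_1+d_2=0$. By (4.2), $d_j$ is also the order of zero of $D_j$. Put $\mu=\omega_0\cdot\omega_1|_{\A_E^\ast}$, where $\omega_0$ is the central character of $\pi_0$. The $L$-function of $r_2$ is $L^S(s,\phi\otimes\mu\kappa^{2j})$. At $s=1$ it has a simple pole if $\mu\kappa^{2j}=1$, and is holomorphic and non-zero otherwise. Shahidi's theorem gives $d_j\leq1$ in the first case and $d_j\leq0$ in the second.

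If the first case never occurs, all $d_j$ vanish. Otherwise it occurs for exactly one $j$, and after twisting $\pi_0$ we may suppose $j=0$. Then $\mu=1$, so the parameters of $\As_{L/E}(\pi_1)\otimes\pi_0$ are self-dual. By unitarity, $\Lambda_2(s)=\overline{\Lambda_1(\bar s)}$. Hence $d_1=d_2\leq0$ and $-2d_1=d_0\leq1$. Again all $d_j$ vanish.
\end{proof}

\begin{proof}[Proof of Theorem B]
If $\pi$ is not general, its Asai $L$-function belongs to a representation of the Weil group, and is good. So let $\pi$ be general, and let $\tilde K$ be the Galois closure of $K/F$.

As ${\rm Gal}(\tilde K/K)\subset S_3$, the form $\pi$ has a base change to every field between $K$ and $\tilde K$ ([AC], [JPSS1]). A cusp form on $\GL(5)$ stays cuspidal in cyclic extensions of degree $2$ or $3$. So $\pi_{\tilde K}$ is general, and hence so are all the intermediate base changes.

By Brauer's theorem, the trivial character of ${\rm Gal}(\tilde K/F)$ is an integral combination of characters induced from one-dimensional characters $\chi$ of nilpotent subgroups $H$. It thus suffices to treat the $\chi$-twisted Asai $L$-function of the base change of $\pi$ to $K\otimes_FE$, relative to $E=\tilde K^H$. A nilpotent subgroup of $S_4$ is a $2$-group or has order $3$.

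If $H$ is a $2$-group, it preserves a partition of the four embeddings into pairs. This gives a quadratic \'etale $E$-algebra $E'$ over which $K\otimes_F E$ is quadratic, and we argue as in [Ra3]. By [Ra1] and [Ra2], the Asai transfer to $\GL(4)/E'$ is isobaric automorphic. Its twisted Asai $L$-function relative to $E'/E$ is a product of Asai and Rankin--Selberg $L$-functions of cusp forms, so it is good.

If $H$ has order $3$, then $K\otimes_F E=E\times L$ with $L/E$ cyclic cubic. Our function is $L^S(s,\As_{L/E}(\pi_1)\otimes\pi_0)$, with $\pi_1$ general and $\chi$ absorbed into $\pi_0$. Proposition 4.1 applies unless $\Ad\,\pi_1$ is $\sigma$-invariant.

In that last case $\pi_1^\sigma\simeq\pi_1\otimes\beta$ for a character $\beta$, by the multiplicity one theorem of [Ra1]. As $\pi_1$ has no self-twist, $\beta\beta^\sigma\beta^{\sigma^2}=1$. Also $\beta^2=\omega_1^\sigma/\omega_1$. So both the cube and the square of $\beta|_{\A_E^\ast}$ are trivial. Hence $\beta=\lambda^\sigma/\lambda$ for a character $\lambda$, and $\pi_1\simeq\pi'_L\otimes\lambda$ for a cusp form $\pi'$ over $E$, with central character $\omega'$ say. Up to a twist, $\As_{L/E}(\pi_1)$ is then
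$$
{\rm sym}^3\pi'\ \boxplus\ (\pi'\otimes\omega'\kappa)\ \boxplus\ (\pi'\otimes\omega'\kappa^2).
$$
This is automorphic by [KSh1], and Rankin--Selberg theory applies.
\end{proof}

\section{Matching poles with Tate classes}

We now prove Theorem A. Say that a semisimple representation $U$ of $\G_k$, pure of weight $0$, has {\it property (P)} if $L^S(s,U)$ is good and its order of pole at $s=1$ is $\dim U^{\G_k}$. By purity, enlarging $S$ has no effect. The property passes to sums, differences and induced representations. Since $V_\ell(2)$ is self-dual, it suffices to prove (P) for each term of (1.1), restricted to $\G_k$.

The Galois action on $H_0$ has finite image. If $\pi$ is CM, then $\rho$ is induced from a character, and $V(\pi)$ is a sum of representations induced from algebraic Hecke characters of weight $0$. In both cases (P) holds over every $k$, by the theorems of Brauer and Hecke. So let $\pi$ be non-CM.

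\begin{result}{Lemma 5.1}
Let $E'$ be a quadratic \'etale algebra over a number field $E$. Let $U$ be a semisimple Galois representation over $E'$, pure of weight $0$, attached to a unitary cusp form on $\GL(a)/E'$. Suppose that no non-zero vector of $\As_{E'/E}(U)$ is fixed by an open subgroup. Then $\As_{E'/E}(U)\otimes\chi$ has property (P) for every $\chi$ of finite order.
\end{result}

\begin{proof}
The $L$-function is good and has no zero at $s=1$, so we need only exclude a pole. If $E'$ is split, it is a Rankin--Selberg function. A pole would make the two forms dual up to $\chi$, and Tchebotarev's theorem would give an invariant vector. If $E'$ is a field, with quadratic character $\delta$, the product of the functions for $\chi$ and $\chi\delta$ is a function of the split type over $E'$. This product has no pole at $s=1$ and neither factor vanishes there. So neither has a pole.
\end{proof}

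We combine potential automorphy with Brauer induction, following Taylor ([Ta2]). Let $k$ be solvable and Galois over the totally real field $k_0$. By [BGGT], Theorem 5.4.1, there is a totally real Galois extension $N/\Q$, containing $\tilde Kk_0$, over which $\rho$ is automorphic. Then all the conjugates of $\rho$, $A$ and $B$ are cuspidal automorphic over $N$, by [GJ], [K] and [KSh2].

By Brauer's theorem for ${\rm Gal}(Nk/k)$, it suffices to prove (P) for $V(\pi)|_{\G_E}\otimes\chi$. Here $k\subset E\subset Nk$, the group $H={\rm Gal}(Nk/E)$ is nilpotent, and $\chi$ is a character of $H$.

Let $U$ be a conjugate of $\rho$, $A$ or $B$. We claim that $U$ is cuspidal automorphic over every field between $E$ and $Nk$ over which it is defined. Such a field has the form $N'k$, where $N'\supset k_0$ is its intersection with $N$, and $N/N'$ is solvable. Automorphy descends from $N$ to $N'$ by [BGGT], Lemma 2.2.2. It then ascends the solvable Galois extension $N'k/N'$ by [AC]. Cuspidality is kept at each step, because $U$ is irreducible on open subgroups and so has no self-twist. This proves the claim. The forms on $\GL(2)$ so obtained are general, by the Zariski density of the image of $\rho$ and Tchebotarev's theorem.

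We now go through the cases of Proposition 1.4.

\medskip

{\it The case $m=4$.} As $H$ is nilpotent, the restrictions of $\alpha_2$ and $\alpha_3$ to $H$ are sums of monomial representations. So $V(\pi)\otimes\chi$ is a sum of representations induced from finite order twists of $1$, $A$ and $B$, over fields as in the claim. Each has property (P), by the theory of standard $L$-functions.

\medskip

{\it The case $m=2$.} The first summand in Proposition 1.4(b) is covered by Lemma 5.1, with $E'=F\otimes E$. The other two give standard $L$-functions.

\medskip

{\it The case $m=1$.} No two of the $\rho^\tau$ become twists of each other on an open subgroup. So the products $\boxtimes$ of the corresponding forms are cuspidal.

Suppose $H$ acts on $I$ through a $2$-group, and choose $E'\subset K\otimes E$ as in the proof of Theorem B. Then $U=\As_{K\otimes E/E'}(\rho)(1)$ is automorphic. It is cuspidal, since its base change to $K\otimes E$ is such a product. Lemma 5.1 applies, by Proposition 1.4(a).

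Otherwise $H$ acts through a group of order $3$. The $L$-function is then $L^S(s,\As_{L/E}(\pi_1)\otimes\pi_0)$, where $\pi_1$ is general and $\Ad\,\pi_1$ is not $\sigma$-invariant. The function $R(s)$ of Proposition 4.1 is the $L$-function of $V(\pi)\otimes\chi$ over $L$. It is holomorphic and non-zero at $s=1$ by the split case of Lemma 5.1. So Proposition 4.1 gives (P), and Theorem A is proved. \qed

\section{The span of the Hirzebruch--Zagier cycles}

Let $F$ be any quadratic subfield of $K$, and let $\theta$ be the involution of $K/F$. The modular cycles attached to $F$ come from the groups $D^\ast$, where $D$ is a quaternion algebra over $F$ with $D\otimes_FK\simeq M_2(K)$. Their span is stable under the Hecke algebra. So its $\pi$-component is $Z_F(\pi)\otimes\pi_f^C$, for a subspace $Z_F(\pi)$ of $T(\pi)$. As $\pi_f$ is irreducible, this subspace may be computed at any deeper level.

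\begin{result}{Proposition 6.1}
Let $\pi$ be non-CM. Then $Z_F(\pi)$ is a line if $F\supset F_\pi$, and is zero otherwise. Different fields $F\supset F_\pi$ give different lines.
\end{result}

\begin{proof}
Poincar\'e duality pairs the components of $\pi$ and $\pi^\vee$, and $F_{\pi^\vee}=F_\pi$. So we may instead study the linear forms on $V(\pi)\otimes\pi_f$ given by integration over the cycles.

Over $\C$, the space $V(\pi)$ has a basis $\Omega_J$ indexed by the subsets $J$ of $I$. The corresponding differential forms are antiholomorphic exactly in the variables in $J$. The non-trivial component of $\GL(2,K_\tau)$ acts by an involution $\iota_\tau$. Up to sign, it adds $\tau$ to $J$ or removes it.

Call $J$ {\it transversal} if it contains exactly one element of each of the two pairs $\{\tau,\tau\theta\}$. The other $\Omega_J$ restrict to zero on the cycles. By Fourier analysis on the connected components, our linear forms are spanned by translates of forms which, for transversal $J$, are given by the periods
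$$
\mathcal P_{D,\mu}(\varphi)=\int_{D^\ast F_\infty^+\backslash D^\ast(\A_F)}\varphi(h)\,\mu({\rm Nrd}\,h)\,dh,\qquad\varphi\in\pi.
$$
Here $\mu$ is a Hecke character of $F$ of finite order.

Suppose $\mathcal P_{D,\mu}\neq0$. At a place $v$ of $F$ which splits into $w,w'$ in $K$, the period forces $\pi_{w'}\simeq\pi_w^\vee\otimes\mu_v^{-1}$. Such $w$ have density one, so Tchebotarev's theorem, applied to $\rho$, gives
$$
\pi^\theta\ \simeq\ \pi^\vee\otimes(\mu\circ N_{K/F})^{-1}. \leqno(6.2)
$$
Hence $F\supset F_\pi$. As $\pi$ has no self-twist, (6.2) determines $\mu\circ N_{K/F}$, and so it determines the signs of $\mu$ at infinity. Our linear form is an eigenvector of the two operators $\iota_\tau\iota_{\tau\theta}$, with eigenvalues depending only on these signs. These operators generate a group permuting the four transversal sets simply transitively. Consequently all our linear forms have the shape $\lambda_F\otimes\lambda'$, for a single form $\lambda_F$ on $V(\pi)$. Moreover $\lambda_F(\Omega_J)\ne0$ exactly when $J$ is transversal. The transversal sets determine $F$, so different fields give non-proportional $\lambda_F$.

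It remains to find a non-zero period when $F\supset F_\pi$. This is the argument of [HLR] and [Ra3]. By (1.3), relation (6.2) holds for some $\mu$ of finite order. The corresponding Rankin--Selberg function has a pole at $s=1$. It is the product of the twists of $L^S(s,\pi;r_{K/F})$ by $\mu$ and by $\mu\delta$, where $\delta$ is the character of $K/F$. So we may assume that the twist by $\mu$ has a pole.

This twist is represented by the integral of $\varphi\cdot(\mu\circ\det)$ against an Eisenstein series on $\GL(2)/F$, and the residue is a multiple of $\mathcal P_{M_2(F),\mu}(\varphi)$ ([Fl]). Take $\varphi$ of transversal type at infinity. The additive character of $K$ used in the unfolding is trivial on $\A_F$, so it has opposite signs at $\tau$ and $\tau\theta$. The product of the two Whittaker functions above a real place is therefore $y^2e^{-a|y|}$ on one half-line, with $a>0$, and zero on the other. Its zeta integral is non-zero at $s=1$. The data at the bad finite places can be chosen with non-zero zeta integrals. Hence the period is non-zero.
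\end{proof}

\begin{proof}[Proof of Theorem C]
Proposition 1.4 gives the dimension of $T(\pi)$. If $F_\pi$ is quadratic, the line $Z_{F_\pi}(\pi)$ is all of $T(\pi)$. If $F_\pi=\Q$, the quadratic subfields of $K$ give distinct lines in the plane $T(\pi)$. There are three such subfields when $K$ is biquadratic, and at most one otherwise.
\end{proof}

\section{Fields without a quadratic subfield}

We prove Corollary D. By Theorem A, it suffices to show that the cuspidal components in question carry no Tate classes. Since $K$ has no quadratic subfield, a non-CM form with $T(\pi)\ne0$ has $F_\pi=\Q$, and then $T(\pi)=\nu\otimes\alpha_2$.

For part (i), note that $\G_k$ contains the commutator subgroup of $\G_\Q$. This subgroup is killed by $\nu$ and maps onto $A_4$, which has no invariants in $\alpha_2$. So $T(\pi)^{\G_k}=0$.

Part (ii) follows from the next statement.

\begin{result}{Proposition 7.1}
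Under the hypotheses of Corollary D(ii), $T(\pi)=0$ for every $\pi$ with $\pi_f^C\ne0$.
\end{result}

\begin{proof}
For each $p$, the prime $\mathfrak p$ provides an inertia group $I_p$ of $\G_\Q$ which lies in $\G_K$, and $\pi$ is unramified at $\mathfrak p$.

Suppose first that $\pi$ is non-CM with $F_\pi=\Q$. This condition is independent of $\ell$. Choose $\ell$ split completely in $K$, and so large that $\rho$ is residually irreducible ([Di], Proposition 3.1) and crystalline above $\ell$. Write $\rho$ as in (1.3).

For $p\neq\ell$, the group $I_p$ acts in $\rho_0$ by the scalar $\eta^{-1}$. So $\eta|_{I_p}$ is invariant under the decomposition group, and extends to it. It also extends for $p=\ell$, where the decomposition group lies in $\G_K$. Almost all of these restrictions are trivial. As $\G_\Q^{\rm ab}=\prod_p\Z_p^\ast$, some character $\eta_0$ of $\G_\Q$ agrees with $\eta$ on every $I_p$.

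Then $\rho_0\otimes\eta_0$ is odd, residually irreducible, unramified outside $\ell$, and crystalline at $\ell$ with weights $0,1$. By the level one case of Serre's conjecture ([Kh]), its reduction comes, up to duality, from a cusp form of weight $2$ on $\SL(2,\Z)$. There is no such form.

Now let $\pi$ be CM, induced from a CM extension $M/K$ by a character of CM type $\Phi_0$. On a small open subgroup, $V(\pi)$ is a sum of sixteen characters indexed by the CM types $\Phi$ of $M$. Up to sign, the Hodge--Tate weights of the character indexed by $\Phi$ are $|g\Phi\cap\Phi_0|-2$, for $g\in\G_\Q$.

Let $W$ be the space of real functions on ${\rm Hom}(M,\overline\Q)$ which are odd under complex conjugation. Then $\G_\Q$ acts on $W$ by signed permutations of an orthonormal basis indexed by $I$. View CM types as $\pm1$-valued elements of $W$. If $T(\pi)\ne0$, the orbit of some $\Phi$ is orthogonal to $\Phi_0$. The orthogonal projector $P$ onto the span of this orbit commutes with $\G_\Q$, and $P\neq0,1$.

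The group $A_4$ is transitive on the points, the pairs and the triples in $I$. So the diagonal entries of $P$ are equal, and $P$ cannot be diagonal. Its off-diagonal entries have a common non-zero absolute value, and the products $P_{hi}P_{ij}P_{jh}$, for distinct $h,i,j$, have a common sign. Change the signs of the basis vectors so that the off-diagonal entries of the first row have this sign. Then all the off-diagonal entries are equal.

It follows that the matrix with all entries $1$ commutes with $\G_\Q$, so its image is a stable line. On this line $\G_\Q$ acts by a quadratic character, whose restriction to $\G_K$ is the character of $M/K$. Being non-trivial, it ramifies at some $p$. Then $M/K$ ramifies at $\mathfrak p$. This is impossible, since $\pi_{\mathfrak p}$ is unramified and is isomorphic to its twist by the character of $M/K$.
\end{proof}

Finally, suppose that $K$ has square-free discriminant. Each inertia group then acts on $I$ trivially or through a transposition, so it fixes an embedding. The inertia groups generate ${\rm Gal}(\tilde K/\Q)$, and a transitive subgroup of $S_4$ generated by transpositions is $S_4$. This justifies the example given after Corollary D.

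\addcontentsline{toc}{section}{Bibliography}
\section*{Bibliography}

\begin{description}
\item[{[A]}] J.~Arthur, {\it The endoscopic classification of representations}, AMS Colloquium Publ. {\bf 61} (2013).
\item[{[AC]}] J.~Arthur and L.~Clozel, {\it Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Studies {\bf 120} (1989).
\item[{[AGIKMS]}] H.~Atobe, W.T.~Gan, A.~Ichino, T.~Kaletha, A.~M\'{\i}nguez and S.W.~Shin, Local intertwining relations and co-tempered $A$-parameters of classical groups, arXiv:2410.13504.
\item[{[BGGT]}] T.~Barnet-Lamb, T.~Gee, D.~Geraghty and R.~Taylor, Potential automorphy and change of weight, Ann. of Math. {\bf 179} (2014).
\item[{[BrL]}] J.-L.~Brylinski and J.-P.~Labesse, Cohomologie d'intersection et fonctions $L$ de certaines vari\'et\'es de Shimura, Ann. Sci. ENS {\bf 17} (1984).
\item[{[CKPS]}] J.~Cogdell, H.~Kim, I.~Piatetski-Shapiro and F.~Shahidi, Functoriality for the classical groups, Publ. Math. IH\'ES {\bf 99} (2004).
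\item[{[Di]}] M.~Dimitrov, Galois representations modulo $p$ and cohomology of Hilbert modular varieties, Ann. Sci. ENS {\bf 38} (2005).
\item[{[Fl]}] Y.~Flicker, Twisted tensors and Euler products, Bull. Soc. Math. France {\bf 116} (1988).
\item[{[GJ]}] S.~Gelbart and H.~Jacquet, A relation between automorphic representations of GL(2) and GL(3), Ann. Sci. ENS {\bf 11} (1978).
\item[{[GH]}] J.~Getz and H.~Hahn, Algebraic cycles and Tate classes on Hilbert modular varieties, Int. J. Number Theory {\bf 10} (2014); arXiv:1507.04422.
\item[{[GRS]}] D.~Ginzburg, S.~Rallis and D.~Soudry, {\it The descent map from automorphic representations of GL$(n)$ to classical groups}, World Scientific (2011).
\item[{[HD]}] C.~Halleck-Dub\'e, The weighted fundamental lemma for non-split groups, arXiv:2611.26750.
\item[{[HLR]}] G.~Harder, R.P.~Langlands and M.~Rapoport, Algebraische Zyklen auf Hilbert-Blumenthal-Fl\"achen, J. reine angew. Math. {\bf 366} (1986).
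\item[{[JPSS1]}] H.~Jacquet, I.~Piatetski-Shapiro and J.~Shalika, Rel\`evement cubique non normal, C. R. Acad. Sci. Paris {\bf 292} (1981).
\item[{[JPSS2]}] H.~Jacquet, I.~Piatetski-Shapiro and J.~Shalika, Rankin--Selberg convolutions, Amer. J. Math. {\bf 105} (1983).
\item[{[JS]}] H.~Jacquet and J.~Shalika, On Euler products and the classification of automorphic forms I, II, Amer. J. Math. {\bf 103} (1981).
\item[{[Kh]}] C.~Khare, Serre's modularity conjecture: the level one case, Duke Math. J. {\bf 134} (2006).
\item[{[K]}] H.~Kim, Functoriality for the exterior square of GL$_4$ and the symmetric fourth of GL$_2$, J. Amer. Math. Soc. {\bf 16} (2003).
\item[{[KSh1]}] H.~Kim and F.~Shahidi, Functorial products for GL$_2\times$GL$_3$ and the symmetric cube for GL$_2$, Ann. of Math. {\bf 155} (2002).
\item[{[KSh2]}] H.~Kim and F.~Shahidi, Cuspidality of symmetric powers with applications, Duke Math. J. {\bf 112} (2002).
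\item[{[Lab]}] J.-P.~Labesse, {\it Cohomologie, stabilisation et changement de base}, Ast\'erisque {\bf 257} (1999).
\item[{[MW]}] C.~M\oe glin and J.-L.~Waldspurger, {\it Stabilisation de la formule des traces tordue}, Progress in Math. {\bf 316}, {\bf 317} (2016).
\item[{[Ne]}] J.~Nekov\'a\v r, Eichler--Shimura relations and semisimplicity of \'etale cohomology of quaternionic Shimura varieties, Ann. Sci. ENS {\bf 51} (2018).
\item[{[Pa]}] S.~Patrikis, {\it Variations on a theorem of Tate}, Mem. Amer. Math. Soc. {\bf 258} (2019).
\item[{[Ra1]}] D.~Ramakrishnan, Modularity of the Rankin--Selberg $L$-series, and multiplicity one for SL(2), Ann. of Math. {\bf 152} (2000).
\item[{[Ra2]}] D.~Ramakrishnan, Modularity of solvable Artin representations of GO(4)-type, IMRN (2002), no.~1.
\item[{[Ra3]}] D.~Ramakrishnan, Algebraic cycles on Hilbert modular fourfolds and poles of $L$-functions, in {\it Algebraic groups and arithmetic}, Tata Institute (2004); arXiv:math/0310162.
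\item[{[Sh1]}] F.~Shahidi, On certain $L$-functions, Amer. J. Math. {\bf 103} (1981).
\item[{[Sh2]}] F.~Shahidi, A proof of Langlands' conjecture on Plancherel measures; complementary series for $p$-adic groups, Ann. of Math. {\bf 132} (1990).
\item[{[Ta1]}] R.~Taylor, On Galois representations associated to Hilbert modular forms, Invent. Math. {\bf 98} (1989).
\item[{[Ta2]}] R.~Taylor, Remarks on a conjecture of Fontaine and Mazur, J. Inst. Math. Jussieu {\bf 1} (2002).
\item[{[Vi]}] C.~Virdol, Non-solvable base change for Hilbert modular representations and zeta functions of twisted quaternionic Shimura varieties, Ann. Fac. Sci. Toulouse {\bf 19} (2010).
\item[{[Xu1]}] B.~Xu, $L$-packets of quasisplit GSp$(2n)$ and GO$(2n)$, Math. Ann. {\bf 370} (2018); arXiv:1503.04897.
\item[{[Xu2]}] B.~Xu, Global $L$-packets of quasisplit GSp$(2n)$ and GO$(2n)$, arXiv:2103.15300.
\end{description}

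\end{document}
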